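\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}

\title{Extending Fourier uniformity to quasi-polylogarithmic intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Fourier uniformity conjecture predicts that the Liouville function correlates with no linear phase on almost all intervals $(x,x+H]$ with $x\asymp X$, as soon as $H\to\infty$. The best unconditional result we know of requires $\log H\ge(\log X)^{2/5+\varepsilon}$. We prove the prediction unconditionally for $\log H\ge(\log\log X)^4$, and we do so for every strongly aperiodic bounded multiplicative function. We treat the short exponential sum as an asymmetric kernel in position and frequency. We first show that its peaks are described by rational numbers of polynomial height. We then prove a decay bound on its slices, and use it to truncate a singular value expansion uniformly in the frequency. The conjecture for more slowly growing $H$ is not settled here.
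\end{abstract}

\section{Introduction}

Shortly after Vinogradov's work on sums of three primes, \citet{Dav} showed that the M\"obius function $\mu$ does not correlate with any phase $e(\alpha n)=e^{2\pi i\alpha n}$ on a long interval. The same holds for the Liouville function $\lambda$. Almost eighty years later, \citet{MR} found cancellation in sums of $\lambda$ over almost all short intervals. The Fourier uniformity conjecture \citep{Tao,MRT20} asks for both phenomena at once. For $g=\lambda$ and any $H\le X$ tending to infinity with $X$, it states that
\begin{equation}\label{eq:FU}
\int_X^{2X}\sup_{\alpha\in\mathbb R}\Big|\sum_{x<n\le x+H}g(n)e(-\alpha n)\Big|\,dx=o(HX).
\end{equation}
It is the first unresolved case in a hierarchy whose logarithmically averaged form is equivalent to the logarithmic Chowla and Sarnak conjectures \citep{Tao}.

With the supremum outside the integral, \cref{eq:FU} is known \citep{MRT15}. The difficulty is that $\alpha$ may depend on $x$. Existing arguments show that $\alpha$ follows an arithmetic formula on some set of $x$. When $H$ is small, that set may be tiny, and far more than $H$ formulas may be in use at once. For this reason the range $H\ge\exp((\log X)^\varepsilon)$ had, to our knowledge, been reached only conditionally.

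Our approach resembles an idea of \citet{JT} from kernel theory. A singular value expansion (SVE) converges in $L^2$, and by itself this says little about pointwise values. They show that if the slices of a kernel have uniformly bounded variation, then its singular values are $\mathcal O(1/n)$, and this decay pays for the passage from $L^2$ to pointwise statements. We face the same gap. The squared modulus of a normalized short exponential sum has uniformly bounded variation in $\alpha$, and its $n$th largest peak is $\mathcal O(1/n)$. The operator that dilates this kernel by primes has an explicit SVE, which number theory controls in $L^2$. We show that the $\mathcal O(1/n)$ decay holds over exponentially longer ranges of $n$ as the operator is iterated, and that this lets us truncate the SVE uniformly in the frequency.

\subsection{Our contributions}
Our main result removes every power of $\log X$ from the condition on $\log H$.

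\begin{theorem*}
For $g=\lambda$ and $g=\mu$, \cref{eq:FU} holds uniformly for $\exp((\log\log X)^4)\le H\le X$.
\end{theorem*}

This is a special case of \Cref{thm:main}, which covers general multiplicative functions. There are two main ingredients. \Cref{thm:digits} describes the peaks by rational numbers, and it needs no expansion property of multiplication by primes. \Cref{thm:trunc} is a truncation theorem that handles all of the resulting formulas simultaneously, so we never have to show that one of them dominates.

\section{Background: Fourier uniformity of multiplicative functions}

We collect the published estimates that we need and then review earlier work. We write $\|\alpha\|$ for the distance from $\alpha$ to $\Z$. All asymptotics are as $X\to\infty$, and $X$ is always large.

\subsection{Classical estimates}
Let $I$ be an interval of length $h\ge1$ and let $|a_n|\le1$. The large sieve inequality and its consequence, Elliott's inequality \citep{Mon,Ell}, state that
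\begin{equation}\label{eq:LS}
\sum_{\alpha\in\mathcal A}\Big|\frac1h\sum_{n\in I}a_ne(\alpha n)\Big|^2\ll1+\frac1{h\Delta},\qquad
\sum_{p\le\sqrt h}\frac1p\Big|\frac ph\sum_{n\in I,\ p\mid n}a_n-\frac1h\sum_{n\in I}a_n\Big|^2\ll1,
\end{equation}
for any $\Delta$-separated set $\mathcal A\subset\mathbb R/\Z$.

Call a set of pairs $(\chi,\tau)$, with $\chi$ a primitive Dirichlet character and $\tau$ real, \emph{well spaced} if distinct pairs with the same $\chi$ have $|\tau-\tau'|\ge1$. If the conductors are at most $Q$, and $|\tau|\le T$ with $T\ge1$, the hybrid large sieve \citep[Chap.~7]{Mon} gives
\begin{equation}\label{eq:hybrid}
\sum_{(\chi,\tau)}\Big|\sum_{n\le V}c_n\bar\chi(n)n^{-i\tau}\Big|^2\ll(V+Q^2T)\log(2V)\sum_n|c_n|^2 .
\end{equation}
The Vinogradov--Korobov bound for the Hurwitz zeta function \citep[Thm.~1]{Ford} implies that, for any character $\psi$ modulo $q$ and fixed $0<c\le1/2$,
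\begin{equation}\label{eq:VK}
L(1-c+it,\psi)\ll_c q\,(|t|+3)^{5c^{3/2}}.
\end{equation}
We also use the Tur\'an--Kubilius inequality, Selberg's upper bound sieve, and basic properties of Shannon entropy $\Ent$.

\subsection{Previous work on short intervals}
\citet{MRT20} proved \cref{eq:FU} for $H\ge X^\varepsilon$, and \citet{MRTTZ} reached $\log H\ge(\log X)^{5/8+\varepsilon}$. \citet{W21,W23} lifted the frequencies to larger scales by building ``pyramids'' and lowered the exponent to $1/2$. \citet{Pil} lowered it to $2/5$. Under the generalized Riemann hypothesis, \citet{W25} reached $H\ge(\log X)^{\psi(X)}$ for any $\psi(X)\to\infty$.

Several parts of our argument come from this literature. Using Elliott's inequality to relate the frequencies of different intervals is due to \citet{MRT20}. Completing two relations to a frequency at a larger scale is Walsh's construction. Treating a sparse set of Dirichlet frequencies with a large prime factor and a Hal\'asz--Montgomery inequality is from \citet{MR}. Conditionally independent copies are a familiar device from entropy proofs in combinatorics, and the two-norm splitting in \Cref{sec:decay} is that of real interpolation theory. What we add is the control of the pyramid by entropy and random walks (\Cref{app:digits}) and the decay and truncation argument (\Cref{sec:decay}).

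\section{Fourier uniformity in quasi-polylogarithmic intervals}

Some hypothesis on $g$ is needed, since $\chi(n)n^{it}$ correlates with linear phases on short intervals.

\begin{definition}
A function $g$ is \emph{strongly aperiodic} if, for all fixed positive integers $a$, $q$, and $A$,
\[
\sup_{|t|\le x^A}\Big|\sum_{n\le x,\ n\equiv a\ (q)}g(n)n^{it}\Big|=o(x),\qquad x\to\infty.
\]
\end{definition}

It is standard that $\lambda$ and $\mu$ have this property, by Hal\'asz's theorem and the Vinogradov--Korobov zero-free region \citep[see][Sec.~1]{MRT15}.

\begin{theorem}\label{thm:main}
Let $g$ be multiplicative and strongly aperiodic with $|g|\le1$. Then \cref{eq:FU} holds uniformly for $\exp((\log\log X)^4)\le H\le X$.
\end{theorem}

\subsection{The kernel and its lift}
Put $L=\log\log X$, $H_0=\exp(L^4/2)$, $Y=X/H_0$, and $C=1002$. For an arithmetic function $f$, define the kernel
\[
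S_f(x,\alpha)=\frac Yx\sum_{x<n\le x+x/Y}f(n)e(-\alpha n),\qquad x>0 .
\]
The inner sum in \cref{eq:FU} equals $\int_x^{x+H}S_g(y,\alpha)\,dy+\mathcal O(H_0+H/Y)$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\mathcal I:=\int_X^{3X}\sup_\alpha|S_g(x,\alpha)|\,\frac{dx}x=o(1).
\end{equation}

A frequency in $\mathbb R/\Z$ cannot be divided by a prime in a unique way, so we lift the kernel to a set where division makes sense. A \emph{setting} consists of a number $P$ with
\begin{equation}\label{eq:P}
L^{7/2}\le\log P\le L^{15/4},
\end{equation}
a set $\cQ$ of at least $P/\log^3X$ primes in $(P,2P]$, and an offset $k_0\in[0,1)$. Note that $\log X=P^{o(1)}$ and $P=H_0^{o(1)}$.

A \emph{label} is a pair $\xi=(k,b)$, where $k\in k_0+\Z$ with $|k|\le X^C$, and $b\in\mathbb Q/\Z$ has a denominator that is at most $X^C$ and has no prime factor in $\cQ$. For $p\in\cQ$, multiplication by $p$ permutes the $b$ with a given denominator. We write $b/p$ for the inverse map. The lifted kernel is
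\[
F_f(x,k,b)=S_f(x,\,b+kY/x).
\]
We measure functions of $(x,\xi)$ in two norms:
\[
\|F\|_2^2=\int_0^\infty\sum_\xi|F(x,\xi)|^2\frac{dx}x,\qquad
\|F\|_*=\sup_{y>0}\int_y^{2y}\max_\xi|F(x,\xi)|\,\frac{dx}x .
\]
Then $\|F\|_*\le\|F\|_2$ and $\|F\|_*\le\sup|F|$. Finally, let
\[
DF(x,k,b)=\E_{p\in\cQ}\,g(p)F(x/p,k,pb),\qquad
UF(x,k,b)=\E_{p\in\cQ}\,\overline{g(p)}F(px,k,b/p).
\]
These operators commute and are contractions in both norms. With respect to $\|\cdot\|_2$ we have $U=D^*$, so $M=DU$ is self-adjoint with spectrum in $[0,1]$.

\subsection{Large sums persist in the lifted kernel}
Our first proposition says that labels of polynomial height detect any failure of \cref{eq:goal}. We prove it in \Cref{app:digits}.

\begin{proposition}\label{prop:lower}
Let $g$ be multiplicative with $|g|\le1$, and fix $\delta>0$. If $X$ is large and $\mathcal I\ge10\delta$, then there is a setting in which
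\[
\int_X^{3X}\max_\xi|MF_g(x,\xi)|\,\frac{dx}x\gg_\delta1 .
\]
\end{proposition}

\subsection{The lifted kernel is uniformly small after averaging}
For one fixed label, the next estimate is of Matom\"aki--Radziwi\l\l\ type. Its content is that the maximum is inside the integral. We prove it in \Cref{sec:decay}.

\begin{proposition}\label{prop:upper}
Under the assumptions of \Cref{thm:main}, uniformly over all settings,
\[
\int_X^{3X}\max_\xi|MF_g(x,\xi)|\,\frac{dx}x=o(1).
\]
\end{proposition}

\Cref{prop:lower,prop:upper} together give \cref{eq:goal}, and hence \Cref{thm:main}.

\section{Decay of slices and uniform truncation}\label{sec:decay}

We write $F\prec(A,B)$ if $F=F_1+F_2$ with $\|F_1\|_2\le A$ and $\|F_2\|_*\le B$.

\subsection{Decay of the slices}
Many labels give almost the same frequency at a given $x$, so a slice $F_f(x,\cdot)$ has no decay. Averaging separates the labels.

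\begin{lemma}\label{lem:decay}
Let $f=\mathcal O(1)$ be supported in $[X/100,200X]$, and let $1\le\ell\le\log X$. Then
\[
U^\ell D^{\ell-1}F_f\prec\big(\mathcal O(e^{3L(\ell-1)}),\ P^{-\ell/5}\big).
\]
\end{lemma}
\begin{proof}
Let $r$ be a product of $\ell-1$ independent uniform primes from $\cQ$, and let $g_r$ be the product of the values of $g$ at these primes. Then $D^{\ell-1}F_f=F_{f'}$, where $f'(n)=\E_r\,g_r\,r\,1_{r\mid n}f(n/r)$. An integer in the support of $f'$ has at most $3\log X$ prime factors in $\cQ$, so $\E_r\,r1_{r\mid n}\le(\log X)^{5(\ell-1)}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:fprime}
\sum_n\frac{|f'(n)|^2}n\le e^{5L(\ell-1)}\sum_n\frac{|f(n)|^2}n\ll e^{5L(\ell-1)}.
\end{equation}

From now on $r$ is a product of $\ell$ such primes. Fix $y$ and put $h=y/Y$. We have
\[
U^\ell F_{f'}(y,k,b)=\E_r\frac{\overline{g_r}}{rh}\sum_{0<n-ry\le rh}f'(n)\,e\Big(-(b/r)n-\frac{kn}{rh}\Big).
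\]
This vanishes unless $h\ge2^{-\ell}$, by the support of $f'$. Choose a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $[0,1]$ and $\hat\varphi$ supported in $(-1,1)$. Regard the exponentials above as functions of $(r,n)$, and give the pairs $(r,n)$ the weight $\Pr(r)(rh)^{-1}\varphi((n-ry)/(rh))$.

Let two labels have difference $(k,b)$, so that $k\in\Z$. By Poisson summation, the inner product of their exponentials has modulus at most
\[
\E_r\sum_{\beta\in b/r+\Z}|\hat\varphi(k+rh\beta)|\le\sum_{s\in b+\Z}|\hat\varphi(k+hs)|\,\Pr(r\text{ divides the numerator of }s).
\]
The term $s=0$ contributes only when $b=0$ and $k=0$. At most $2^{\ell+2}$ other values of $s$ contribute. Each has a nonzero numerator of size $X^{\mathcal O(1)}$, which $r$ divides with probability at most $(\mathcal O(\log X)/|\cQ|)^\ell$. The Gram matrix of the exponentials therefore has diagonal entries $\mathcal O(1)$ and off-diagonal entries at most $P^{-\ell/2}$ in modulus. For any set $\Xi$ of at most $\lceil P^{\ell/2}\rceil$ labels, duality gives
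\[
\sum_{\xi\in\Xi}|U^\ell F_{f'}(y,\xi)|^2\ll m(y)^2:=\E_r\frac1{rh}\sum_{0<n-ry\le rh}|f'(n)|^2 .
\]
In particular, the $j$th largest squared entry of the slice is $\mathcal O(m(y)^2/j)$ for $j\le\lceil P^{\ell/2}\rceil$.

Put the $\lceil P^{\ell/2}\rceil$ largest entries of each slice in $F_1$ and any others in $F_2$. Then $|F_2(y,\xi)|\ll P^{-\ell/4}m(y)$. Since $\int m(y)^2dy/y=\sum_n|f'(n)|^2/n$, the lemma follows from \cref{eq:fprime}.
\end{proof}

\subsection{Truncating the expansion uniformly}
Suppose that $G$ involves only small singular values of $D$. Then a high power of $M$ makes $G$ negligible, even after summing over all labels. The next theorem uses the decay of the slices to bring this conclusion down to a bounded power. Put $\Theta=L^{16/5}$.

\begin{theorem}[Uniform truncation]\label{thm:trunc}
Let $\ell_1$ be a power of two with $512\le\ell_1\le\log X$. Suppose that $\|M^{\ell_1}G\|_2\le e^{-\Theta\ell_1}$ and that
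\[
M^mG\prec\big(L^9e^{3L(m-1)},\ e^{-\Theta m}\big),\qquad1\le m\le\ell_1 .
\]
Then $\|M^{512}G\|_*=o(1)$.
\end{theorem}
\begin{proof}
For $\ell=\ell_1,\ell_1/2,\dots,512$, define $\delta_{\ell_1}=L^{-1/10}$ and $\delta_\ell=\delta_{2\ell}\,e^{5/L}L^{10/\ell}$. There are at most $2L$ steps, so
\[
L^{-1/10}\le\delta_\ell\le e^{10}L^{-1/10+20/512}=o(1).
\]
It suffices to prove, by downward induction, that
\begin{equation}\label{eq:ind}
M^\ell G\prec\big(\delta_\ell^{\,\ell},\ e^{-\Theta\ell/(2L^2)}\big).
\end{equation}
This holds for $\ell_1$. Assume it for $2\ell$, and set
\[
\delta=\delta_{2\ell},\qquad d=\lceil L\ell/\delta\rceil,\qquad s=\delta d\ge L\ell,\qquad m=\lceil\ell/L^2\rceil .
\]
Consider the polynomial $B(v)=\sum_{i\ge s}\binom div^i(1-v)^{d-i}$, which is divisible by $v^\ell$. We have
\[
v^\ell=R_1(v)\,v^{2\ell}+R_2(v)\,v^m,\qquad R_1=v^{-\ell}B,\quad R_2=v^{\ell-m}(1-B).
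\]
The absolute values of the coefficients of either $R_1$ or $R_2$ sum to at most $3^d$. This bounds the norms of $R_1(M)$ and $R_2(M)$ with respect to $\|\cdot\|_*$.

For the other norm, let $v\in[0,1]$ and $u=v/\delta$. Chernoff's bounds give $B(v)\le(ue^{1-u})^s$ for $u\le1$, and $1-B(v)\le(ue^{1-u})^s$ for $u\ge1$. For $|j|\le\ell$,
\[
\max_{u>0}u^j(ue^{1-u})^s=\exp\big((s+j)\log(1+j/s)-j\big)\le e^{j^2/s}\le e^{\ell/L}.
\]
Hence $|R_1|\le\delta^{-\ell}e^{\ell/L}$ and $|R_2|\le\delta^{\ell-m}e^{\ell/L}$ on $[0,1]$. By the spectral theorem, these bound the operator norms with respect to $\|\cdot\|_2$.

Now insert the splittings of $M^{2\ell}G$ and $M^mG$ into $M^\ell G=R_1(M)M^{2\ell}G+R_2(M)M^mG$. Since $m-1\le\ell/L^2$, the first component has norm at most
\[
\delta^\ell e^{\ell/L}\big(1+\delta^{-m}L^9e^{3L(m-1)}\big)\le\delta^\ell e^{5\ell/L}L^{10}=\delta_\ell^{\,\ell}.
\]
The second has norm at most $2\cdot3^de^{-\Theta\ell/L^2}$. As $d\le2L^{11/10}\ell$ and $\Theta/L^2=L^{6/5}$, this proves \cref{eq:ind}.
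\end{proof}

\subsection{Proof of the upper bound}
It remains to remove the large singular values. For this we replace $g$ by a nearby function with a large prime factor. Fix a small $\eta>0$, let $V$ run over the powers of two in $[X^\eta,X^{1/4}]$, and put
\begin{equation}\label{eq:f}
\mathcal L=\sum_V\sum_{V<p\le2V}\frac1p,\qquad
f(n)=\frac1{\mathcal L}\sum_V\sum_{\substack{n=pm,\ V<p\le2V\\ X/(100V)<m\le100X/V}}g(p)g(m).
\end{equation}
Then $f=\mathcal O_\eta(1)$ is supported in $[X/100,200X]$, and $\mathcal L=\log(1/\eta)+\mathcal O(1)$. The following lemma is proved in \Cref{app:large}. Its implied constants may depend on $\eta$.

\begin{lemma}\label{lem:large}
Let $g$ be as in \Cref{thm:main}. There are a power of two $\ell_1\in[512,\log X]$ and a decomposition $F_f=E+G$ such that:
(i) $\|E\|_*=o(1)$,
(ii) $E\prec(\mathcal O(L^8m^3),\mathcal O(e^{-5\Theta m/4}))$ for $1\le m\le\ell_1$, and
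(iii) $\|M^{\ell_1}G\|_2\le e^{-\Theta\ell_1}$.
\end{lemma}

\begin{proof}[Proof of \Cref{prop:upper}]
By \Cref{lem:decay} and parts (ii) and (iii), $G=F_f-E$ satisfies the hypotheses of \Cref{thm:trunc}. With part (i), this gives $\|M^{512}F_f\|_*=o(1)$.

Fix $d$ and let $\Psi(v)=(1-v^{512})^d$. Write $MF_f=\Psi(M)D(UF_f)+(1-\Psi(M))MF_f$. Applying \Cref{lem:decay} with $\ell=1$ to $UF_f$, we obtain
\[
\|MF_f\|_*\ll_\eta\max_{0\le v\le1}\sqrt v\,\Psi(v)+2^dP^{-1/5}+2^d\|M^{512}F_f\|_* .
\]
Letting $X\to\infty$ and then $d\to\infty$ shows that $\|MF_f\|_*=o(1)$.

On $[X/10,10X]$, apart from $o(X)$ integers with a repeated large prime factor, $f(n)$ equals $g(n)/\mathcal L$ times the number of primes in \cref{eq:f} dividing $n$. The Tur\'an--Kubilius inequality gives $\sum|f(n)-g(n)|\ll X\mathcal L^{-1/2}$ on that range, with an absolute constant. So the integral in \Cref{prop:upper} is $\mathcal O(\mathcal L^{-1/2})+o(1)$. Now let $\eta\to0$.
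\end{proof}

\section{Conclusion}

We have proved Fourier uniformity unconditionally in intervals of length at least $\exp((\log\log X)^4)$. Rational labels describe the peaks of the short exponential sum, and decay in the slices of the lifted kernel turns $L^2$ information about an SVE into a bound that is uniform in the frequency. We have not optimized the exponent $4$. Our range does not reach Walsh's conditional one, and the method does not prove the full conjecture, because labels are separated only by primes much larger than $\log X$.

\begin{thebibliography}{99}\small
\bibitem[Davenport(1937)]{Dav} H.~Davenport. On some infinite series involving arithmetical functions (II). \emph{Quart. J. Math.}, 8, 1937.
\bibitem[Elliott(1979)]{Ell} P.~D.~T.~A. Elliott. \emph{Probabilistic Number Theory I}. Springer, 1979.
\bibitem[Ford(2002)]{Ford} K.~Ford. Vinogradov's integral and bounds for the Riemann zeta function. \emph{Proc. London Math. Soc.}, 85, 2002.
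\bibitem[Jeong and Townsend(2024)]{JT} S.~Jeong and A.~Townsend. Extending Mercer's expansion to indefinite and asymmetric kernels. arXiv:2409.16453, 2024.
\bibitem[Matom\"aki and Radziwi{\l}{\l}(2016)]{MR} K.~Matom\"aki and M.~Radziwi{\l}{\l}. Multiplicative functions in short intervals. \emph{Ann. of Math.}, 183, 2016.
\bibitem[Matom\"aki et~al.(2015)]{MRT15} K.~Matom\"aki, M.~Radziwi{\l}{\l}, and T.~Tao. An averaged form of Chowla's conjecture. \emph{Algebra Number Theory}, 9, 2015.
\bibitem[Matom\"aki et~al.(2020)]{MRT20} K.~Matom\"aki, M.~Radziwi{\l}{\l}, and T.~Tao. Fourier uniformity of bounded multiplicative functions in short intervals on average. \emph{Invent. Math.}, 220, 2020.
\bibitem[Matom\"aki et~al.(2023)]{MRTTZ} K.~Matom\"aki, M.~Radziwi{\l}{\l}, T.~Tao, J.~Ter\"av\"ainen, and T.~Ziegler. Higher uniformity of bounded multiplicative functions in short intervals on average. \emph{Ann. of Math.}, 197, 2023.
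\bibitem[Montgomery(1971)]{Mon} H.~L. Montgomery. \emph{Topics in Multiplicative Number Theory}. Springer, 1971.
\bibitem[Pilatte(2026)]{Pil} C.~Pilatte. Improved bounds for the Fourier uniformity conjecture. Preprint, 2026.
\bibitem[Tao(2017)]{Tao} T.~Tao. Equivalence of the logarithmically averaged Chowla and Sarnak conjectures. In \emph{Number Theory: Diophantine Problems, Uniform Distribution and Applications}. Springer, 2017.
\bibitem[Walsh(2021)]{W21} M.~N. Walsh. Local uniformity through larger scales. \emph{Geom. Funct. Anal.}, 31, 2021.
\bibitem[Walsh(2023)]{W23} M.~N. Walsh. Phase relations and pyramids. Preprint, 2023.
\bibitem[Walsh(2025)]{W25} M.~N. Walsh. Stability under scaling in the local phases of multiplicative functions. \emph{Invent. Math.}, 2025.
\end{thebibliography}

\appendix

\section{The peaks are described by rational numbers}\label{app:digits}

We prove a combinatorial theorem and then deduce \Cref{prop:lower} from it.

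\subsection{A structure theorem for approximate dilations}
Let $P$ satisfy \cref{eq:P}, let $\cP$ be the set of all primes in $(P,2P]$, and put $N=|\cP|$. Fix a map $\sigma:\cP\to\Z\cap[0,X]$.

A \emph{point} is a pair $z=(u_z,\alpha_z)\in\Z\times[0,1)$, and $u_z$ is its \emph{position}. An \emph{$\eta$-edge} is a triple $(w,z,p)$, with upper point $w$, lower point $z$, and $p\in\cP$, such that
\[
u_w=u_z+\sigma(p),\qquad\|p\alpha_w-\alpha_z\|\le\eta .
\]
Its \emph{digit} is the integer $m$ nearest to $p\alpha_w-\alpha_z$. A rational number $\rho$ \emph{explains} the edge if its denominator is prime to $p$ and $\rho+m\equiv0\pmod p$.

For a finitely supported random edge, define the random variables $a=N\Pr(p\mid z)$ and $b=N\Pr(p\mid w)$. A \emph{wedge} is a pair of copies $(w',z,p)$ and $(w'',z,q)$ of the random edge that are conditionally independent given their common lower point. We denote their digits by $m'$ and $m''$.

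\begin{theorem}\label{thm:digits}
Fix $K\ge1$ and let $\eta_0\asymp P/H_0$. Consider a random $\eta_0$-edge such that $|u_w|\le X$, the point $w$ is determined by $(z,p)$, $ab\le K$, and each position carries at most $K$ lower points. Then there is a rational-valued function $\rho(w)$, with denominator and absolute value at most $X^{1001}$, such that $p\rho(w')-m'$ explains $(w'',z,q)$ for a random wedge with probability $1-o(1)$.
\end{theorem}

We construct random edges at successively finer resolutions. Put
\[
\epsilon=10^{-3},\qquad j=\Big\lceil\frac{1000\log X}{\log P}\Big\rceil,\qquad\eta_i=\eta_0P^{-i/2},\qquad W_i=KP^{3\epsilon i}.
\]
These choices give $W_{i+1}\le\eta_i^{-1/100}$ for all $i$, and $X^2W_{j+1}\le\eta_j^{-1/100}$. A random $\eta_i$-edge has \emph{level $i$} if $|u_w|\le(i+1)X$, the point $w$ is determined by $(z,p)$, $ab\le P^\epsilon$, and each position carries at most $W_i$ lower points. The edge in the theorem has level $0$.

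Consider an edge of level $i$. Each of the events $a\le P^{-\epsilon}$ and $b\le P^{-\epsilon}$ has probability at most $P^{-\epsilon}$. So with probability at least $1-2P^{-\epsilon}$ the edge is \emph{typical}, meaning that $a,b\le P^{2\epsilon}$.

Call an upper point \emph{rich} if its edges use at least $NP^{-3\epsilon}$ primes. The probability that the edge is typical and $w$ is not rich is at most $P^{-\epsilon}$. At most $NW_i$ pairs $(z,p)$ lead to a given position, and each determines $w$. Hence every position carries at most $W_{i+1}$ rich points.

For a wedge with $p\ne q$, choose an integer $m^*$ with $m^*\equiv m'\pmod p$ and $m^*\equiv m''\pmod q$. Define its \emph{apex} and its \emph{branch} by
\[
\beta=\frac{\alpha_z+m^*}{pq}\bmod1,\qquad\zeta=\frac{m^*-m'}p\bmod q .
\]
The apex is symmetric in the two edges, and
\begin{equation}\label{eq:apex}
\Big\|\beta-\frac{\alpha_{w'}+\zeta}q\Big\|\le\frac{\eta_i}{P^2},\qquad p\zeta\equiv m''-m'\pmod q .
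\end{equation}
If $p=q$, set $\zeta=0$.

\begin{lemma}[The branch is almost determined]\label{lem:branch}
At level $i\le j$, the branch $\zeta$ agrees with a function of $(w',q)$ with probability at least $1-P^{-\epsilon/4}$.
\end{lemma}
\begin{proof}
Call $(w',q)$ and $(w'',p)$ the first and second \emph{lines} of the wedge. Swapping the two edges preserves the law of the wedge and swaps its lines. Call a wedge \emph{regular} if $p\ne q$, both upper points are rich, and $\Pr(p\mid w',q)\le P^{-1/2}$.

On the event that both edges are typical, a triple $(w',p,q)$ has probability at most $\Pr(w')P^{4\epsilon}/N^2$. For each $(w',q)$, at most $P^{1/2}+1$ primes $p$ violate the first or the last condition. Thus a wedge is irregular with probability $\mathcal O(P^{-\epsilon})$.

Form a stationary sequence of wedges indexed by $s\ge0$. Wedge $s$ is sampled conditionally on its first line being the second line of wedge $s-1$. Let $q_s$ be the prime of this shared line, and let $\beta_s$ be the apex of wedge $s$. The integer $u_{w'}+\sigma(q)=u_{w''}+\sigma(p)$ is constant along the sequence.

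Call $s\ge1$ a \emph{turn} if the branch of wedge $s$ differs from the branch of the swapped wedge $s-1$. Given the shared line, these two branches are independent and identically distributed. If the lemma is false, each $s$ is therefore a turn with probability at least $P^{-\epsilon/4}$. Put
\[
t=\Big\lfloor\frac{\log(1/\eta_i)}{3\log P}\Big\rfloor,\qquad T=\lceil2tP^{\epsilon/4}\rceil,
\]
and note that $t\to\infty$ and $t\le\log X$. The expected number of turns in $[1,T]$ is at least $2t$, so there are at least $t$ turns with probability at least $t/T$. It follows that the event
\[
\mathcal T=\{\text{wedges }0,\dots,T\text{ are regular and there are at least }t\text{ turns in }[1,T]\}
\]
has probability at least $t/T-\mathcal O(TP^{-\epsilon})\ge P^{-\epsilon/4}/4$.

We now bound $\Pr(\mathcal T)$ from above, conditionally on wedge $0$. On $\mathcal T$, let $s^*$ be the $t$th turn. By \cref{eq:apex}, $\beta_{s^*}-\beta_0$ is within $2T\eta_i/P^2$ of a fraction
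\[
\varrho=\sum_{\text{turns }s\le s^*}\frac{c_s}{q_s}\bmod1,\qquad q_s\nmid c_s .
\]
Also, $\beta_{s^*}$ is determined to within $\eta_i/P^2$ by the first line and the branch of wedge $s^*$. There are at most $2PNW_{i+1}$ choices for these. Distinct fractions with denominators at most $(2P)^t$ are more than $2\eta_i$ apart. So $\varrho$ has at most $2P^2W_{i+1}\le2P^{2+3(t+1)/100}$ possible values.

Fix one such value. A prime that occurs at exactly one of the first $t$ turns divides the denominator of $\varrho$. Hence, for at least $t/2-1$ times $s\in[2,T]$, the prime $q_s$ either divides that denominator or is among $q_1,\dots,q_{s-1}$. For a given $s$, conditionally on wedges $0,\dots,s-2$, the probability that this happens and wedge $s-1$ is regular is at most $2TP^{-1/2}$. A union bound over the times shows that this value of $\varrho$ contributes at most $(2T^2P^{-1/2})^{t/2-1}\le P^{-t/5}$. Summing over $\varrho$ gives $\Pr(\mathcal T)\le P^{-1}$, a contradiction.
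\end{proof}

We can now move up one level. Partition $\mathbb R/\Z$ into equal arcs of length $\asymp\eta_iP^{-7/4}$. For a wedge with $p\ne q$, let $v$ be the point with position $u_z+\sigma(p)+\sigma(q)$ whose frequency is the center of the arc containing $\beta$. By \cref{eq:apex}, $(v,w',q)$ is an $\eta_{i+1}$-edge whose digit is congruent to $\zeta$ modulo $q$. If $p=q$, let $v$ be a dummy symbol. In both cases $v$ is symmetric in the two edges.

If the partition is rotated at random, then $\beta$ and $(\alpha_{w'}+\zeta)/q$ lie in different arcs with probability $\mathcal O(P^{-1/4})$. By \Cref{lem:branch}, we can therefore fix a rotation and a point-valued function $v^*$ such that the event
\[
\mathcal G=\{w'\text{ is rich and }v=v^*(w',q)\}
\]
has probability $1-\mathcal O(P^{-\epsilon/4})$. Let $\nu^*$ be the law of $(v,w',q)$ restricted to $\mathcal G$, without renormalization.

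For a finite measure $\nu$ on triples, let $\Phi(\nu)=\sum_e\nu(e)\log(a(e)b(e))$, with $a$ and $b$ computed from $\nu$. This functional is homogeneous of degree one. For a probability measure it equals $2\log N-\Ent(p\mid z)-\Ent(p\mid w)$, which is nonnegative.

\begin{lemma}[Lifting loses little mass]\label{lem:lift}
Starting from the edge in \Cref{thm:digits}, there are random edges of levels $1,\dots,j$ with the following property. The law at level $i+1$ is $\nu/(1-\gamma_i)$ for some $\nu\le\nu^*$, where $\nu^*$ is built from level $i$, and $\sum_{i<j}\gamma_i=o(1)$.
\end{lemma}
\begin{proof}
Let $\Phi_i$ be the value of $\Phi$ at level $i$. Assume inductively that $\Phi_i\le\log K+1$. On $\mathcal G$ the point $v$ is a function of $(w',q)$, and $\mathcal G$ is determined by $(v,w',q)$. By symmetry,
\[
\Ent(q\mid v)=\Ent(p\mid v)\ge\Ent(p\mid v,w',q)\ge\Ent(p\mid w',q)-\Ent(1_{\mathcal G})-\Pr(\mathcal G^c)\log N .
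\]
The chain rule and conditional independence give
\[
\Ent(q\mid w')+\Ent(p\mid w',q)=\Ent(p\mid w')+\Ent(q\mid w',p)\ge\Ent(p\mid w')+\Ent(q\mid z).
\]
So the law of $(v,w',q)$ has $\Phi\le\Phi_i+\mathcal O(P^{-\epsilon/5})$. Conditioning on $1_{\mathcal G}$ lowers each of the two entropies by at most $\Ent(1_{\mathcal G})$, and $\Phi\ge0$ on the complement of $\mathcal G$. Hence also $\Phi(\nu^*)\le\Phi_i+\mathcal O(P^{-\epsilon/5})$.

Among the measures $0\le\nu\le\nu^*$, choose one that minimizes $\Phi(\nu)-\epsilon|\nu|\log P$, where $|\nu|=1-\gamma_i$ is the total mass. When $\nu(e)>0$, the derivative of $\Phi$ with respect to $\nu(e)$ is $\log(a(e)b(e))$. Thus $ab\le P^\epsilon$ on the support of $\nu$. Comparing $\nu$ with $\nu^*$ gives
\[
\Phi(\nu)+\epsilon\gamma_i\log P\le\Phi_i+\mathcal O(P^{-\epsilon/5}).
\]
In particular $\gamma_i=o(1)$, and the normalization of $\nu$ has level $i+1$. Normalizing increases $\Phi$ by $\mathcal O_K(\gamma_i)$, so
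\[
\Phi_{i+1}+\tfrac12\epsilon\gamma_i\log P\le\Phi_i+\mathcal O(P^{-\epsilon/5}).
\]
Since $jP^{-\epsilon/5}=o(1)$, summing these inequalities closes the induction and gives $\sum_i\gamma_i\ll_K1/\log P$.
\end{proof}

At level $j$ there are so few points, compared with the resolution, that their frequencies must be close to rational numbers.

\begin{lemma}[The top level is rational]\label{lem:top}
At level $j$ there is a rational-valued function $\rho_j(z)$, with denominator at most $\eta_j^{-1/8}$ and $|\rho_j|\le2$, that explains the edge with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Write $\eta=\eta_j$ and $t=\lfloor\log(1/\eta)/(20\log P)\rfloor$. Call $w$ \emph{major} if $\|Q\alpha_w\|\le\eta^{3/4}$ for some $1\le Q\le\eta^{-1/8}$.

Run the stationary Markov chain $w_0,\dots,w_t$ whose steps go from $w'$ to $w''$ along a wedge, with primes $p_s$ and $q_s$. With $r=\prod p_s$ and $r'=\prod q_s$, we have
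\[
\|r\alpha_{w_0}-r'\alpha_{w_t}\|\le2t(2P)^{t-1}\eta .
\]
If two paths have the same endpoints and $r_1/r_1'\ne r_2/r_2'$, then $w_0$ is major, with $Q=|r_1r_2'-r_2r_1'|$. There are at most $X^2W_{j+1}\le P^{(t+1)/5}$ rich points in total. So if $w_0$ is not major, the ratio $r/r'$ takes at most $P^{(t+1)/5}$ values on paths from $w_0$ to rich points.

Given the past, the probability that the next edge is typical and uses a prescribed prime is at most $P^{2\epsilon}/N$. Hence, with probability $1-o(1)$, all $2t$ edges are typical, their primes are distinct, and $w_t$ is rich. On this event, a given ratio has probability at most $(t!)^2(P^{2\epsilon}/N)^{2t}\le P^{-t}$, conditionally on $w_0$. Therefore $w_0$ is major with probability $1-o(1)$.

For each major $w$, fix a rational $\rho_w$ with denominator at most $\eta^{-1/8}$ and $|\alpha_w-\rho_w|\le\eta^{3/4}$. This denominator has $\mathcal O(\log X)$ prime factors, so $p$ divides it with probability $o(1)$. Otherwise $p\rho_w-m$ explains the edge and lies within $3P\eta^{3/4}$ of $\alpha_z$. At most one rational with denominator at most $\eta^{-1/8}$ is that close to $\alpha_z$. Let $\rho_j(z)$ be this rational, or $0$ if there is none.
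\end{proof}

\begin{proof}[Proof of \Cref{thm:digits}]
Suppose that a function $\rho_{i+1}$ of the lower point explains the edge of level $i+1$ with probability $s_{i+1}$. Extend it by zero to all upper points of level $i$. By \Cref{lem:lift}, a wedge of level $i$ has $p\ne q$ and $\rho_{i+1}(w')+\zeta\equiv0\pmod q$ with probability at least $s_{i+1}-\gamma_i$. By \cref{eq:apex}, in that case
\begin{equation}\label{eq:descend}
p\rho_{i+1}(w')-m'\quad\text{explains}\quad(w'',z,q).
\end{equation}
This rational depends only on the first edge of the wedge, which is independent of the second given $z$. Fixing the best first edge for each $z$ gives a function $\rho_i(z)$ with $s_i\ge s_{i+1}-\gamma_i$.

Each step multiplies $\max|\rho|+1$ by at most $3P$ and does not increase denominators. Start from \Cref{lem:top}, and note that $(3P)^j=X^{1000+o(1)}$ and $1/\eta_j=X^{500+o(1)}$. The case $i=0$ of \cref{eq:descend} proves the theorem with $\rho=\rho_1$.
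\end{proof}

\subsection{From peaks to labels}

\begin{proof}[Proof of \Cref{prop:lower}]
Write $S=S_g$ and $\theta=(\log L)^{-1/10}$. Call a pair $(x,p)$ \emph{good} if
\[
|S(x,\alpha)-g(p)S(x/p,p\alpha)|\le\theta\quad\text{whenever }|S(x,\alpha)|\ge\theta .
\]

\emph{Choice of $P$.} Let $x\in[X/2,6X]$, and let $P<p\le2P$ for some $P$ as in \cref{eq:P}. Up to an error $\mathcal O(1/p)$, the quantity $g(p)S(x/p,p\alpha)$ is $p$ times the part of $S(x,\alpha)$ with $p\mid n$. After multiplication by $e(\alpha x)$, both it and $S(x,\alpha)$ are $\mathcal O(H_0)$-Lipschitz in $\alpha$.

By the large sieve, the set $\{\alpha:|S(x,\alpha)|\ge\theta\}$ has a net of $\mathcal O(\theta^{-3})$ points whose mesh is a small multiple of $\theta/H_0$. Elliott's inequality at these points shows that $\sum1/p\ll\theta^{-5}$ over the bad primes. The sum of $1/p$ over the whole range is $\gg\log L$. We can therefore fix $P$ satisfying \cref{eq:P} with
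\begin{equation}\label{eq:good}
\int_{X/2}^{6X}\Pr_{p\in\cP}\big((x,p)\text{ is bad}\big)\frac{dx}x=o(1).
\end{equation}

\emph{The random edge.} For fixed $\kappa>0$ and $x\ge X/(4P)$, the value of $|S(x,\alpha)|$ changes by $\mathcal O(\kappa)$ when $\log x$ changes by $\mathcal O(\kappa/Y)$ and $\alpha$ changes by $\mathcal O(\kappa Y/x)$. Take $\kappa$ to be a small enough absolute multiple of $\delta$ that each such change below is at most $\delta$. From now on, constants in $\ll$ and $\gg$ may depend on $\delta$.

Let $x_u=x_0e^{\kappa u/Y}$, and let $\sigma(p)$ be the integer nearest to $(Y/\kappa)\log p$. By \cref{eq:good}, we can choose $x_0\in[X,Xe^{\kappa/Y})$ so that only $o(NY)$ pairs $(x_u,p)$ with $x_u\in[X,3X]$ are bad. Since $\mathcal I\ge10\delta$, there are $\gg Y$ integers $u$ with $[x_u,x_{u+1})\subset[X,3X]$ and $|S(x_u,\alpha_u)|\ge3\delta$ for some $\alpha_u\in[0,1)$. These give the upper points $w=(u,\alpha_u)$, one for each such $u$.

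For each good $(x_u,p)$, join $w$ to the lower point $z$ with position $u-\sigma(p)$ whose frequency is $p\alpha_u$ rounded to a fixed grid of mesh $\eta_0\approx\kappa P/H_0$. Then $|g(p)|\ge\delta$ and $|S(x_{u_z},\alpha_z)|\ge\delta$. By the large sieve, each position carries $\ll1$ lower points.

This bipartite graph has $\gg NY$ edges and $\ll Y$ vertices, and each vertex has at most one edge per prime. Repeatedly deleting vertices of small degree leaves a subgraph with $\gg NY$ edges and minimum degree $\gg N$. Its uniformly random edge satisfies the hypotheses of \Cref{thm:digits}. Call $(u,p,q)$ \emph{successful} if it comes from a wedge with $u_{w'}=u$ for which the conclusion of that theorem holds. Each wedge has probability $\ll1/(N^2Y)$, so there are $\gg N^2Y$ successful triples.

\emph{The setting.} Choose $k_0$ uniformly in $[0,1)$. Independently, choose a uniformly random $\cQ\subset\cP$ of size $\lceil P/\log^3X\rceil$. Let $w=(u,\alpha_u)$ be an upper point, let $x\in[x_u,x_{u+1})$, and put $\rho=\rho(w)$.

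With probability $1-o(1)$, the denominator of $\rho$ has no prime factor in $\cQ$. With probability $2\kappa$, some $k\in k_0+\Z$ is within $\kappa$ of $(\alpha_u-\rho)x/Y$. Suppose that both events occur, and let $b=\rho\bmod1$. Then $(k,b)$ is a label, and $\alpha=b+kY/x$ satisfies $|S(x,\alpha)|\ge2\delta$. We have
\[
MF_g(x,k,b)=\E_{p,q\in\cQ}\,T_{p,q},\qquad T_{p,q}=g(p)\overline{g(q)}\,S(qx/p,\beta_{p,q}),\qquad\beta_{p,q}=(pb)/q+\frac{pkY}{qx}.
\]

Note that $q\beta_{p,q}\equiv p\alpha\pmod1$. If $(x,p)$ and $(qx/p,q)$ are good, then either $|T_{p,q}|<\theta$ or $T_{p,q}=|g(q)|^2S(x,\alpha)+\mathcal O(\theta)$. In both cases $T_{p,q}$ is within $\mathcal O(\theta)$ of a nonnegative multiple of $S(x,\alpha)$. Therefore
\begin{equation}\label{eq:nocancel}
|MF_g(x,k,b)|\ge\E_{p,q\in\cQ}|T_{p,q}|-\mathcal O(\theta)-\mathcal O\Big(\Pr_{p,q\in\cQ}\big((x,p)\text{ or }(qx/p,q)\text{ is bad}\big)\Big).
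\end{equation}
If $(u,p,q)$ is successful, then $(p\rho-m'+m'')/q$ has denominator dividing that of $\rho$, so it represents $(pb)/q$. Hence, modulo $1$,
\[
\beta_{p,q}=\frac{p\alpha_u-m'+m''}q+\mathcal O(\kappa/H_0)=\alpha_{w''}+\mathcal O(\kappa/H_0),
\]
and so $|T_{p,q}|\ge\delta^3$.

Integrate \cref{eq:nocancel} over the $x$ for which the two events occur, and average over $k_0$ and $\cQ$. A random pair from $\cQ$ is within $o(1)$ of a uniform pair from $\cP$ in total variation. The successful triples contribute $\gg1$, and the error terms are $o(1)$ by \cref{eq:good}. Some choice of $k_0$ and $\cQ$ therefore has the required property.
\end{proof}

\section{The contribution of the large singular values}\label{app:large}

We prove \Cref{lem:large}. Implied constants in this appendix may depend on the parameter $\eta$ of \cref{eq:f}. We begin with an inequality of Hal\'asz--Montgomery type.

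\begin{lemma}\label{lem:HM}
Consider a well-spaced set of $X^{o(1)}$ pairs $(\chi,\tau)$ with conductors $X^{o(1)}$ and $|\tau|\le X^{10C}$. Let $X^\eta\le V\le X$, and let $|c_n|\le1$ be supported in $[V,10^4V]$. Then
\[
\sum_{(\chi,\tau)}\Big|\sum_nc_n\bar\chi(n)n^{-1-i\tau}\Big|^2\ll1 .
\]
If $c_n$ is supported on the primes, the bound improves to $(\log X)^{-2}$.
\end{lemma}
\begin{proof}
Fix a smooth $W\ge1_{[1,10^4]}$ with compact support in $(0,\infty)$, and let $\tilde W$ be its Mellin transform. Let $\psi$ be a character modulo $q=X^{o(1)}$, let $|t|\le2X^{10C}$, and let $V'\ge X^{\eta/2}$. For a small enough $c=c(\eta)>0$, moving the contour to the line $\Re s=1-c$ and using \cref{eq:VK} gives
\[
\sum_n\psi(n)n^{it}W(n/V')=1_{\psi\text{ principal}}\frac{\phi(q)}q(V')^{1+it}\tilde W(1+it)+\mathcal O\big((V')^{1-c/2}\big).
\]
So the Gram matrix of the functions $\chi(n)n^{i\tau}$, with weight $W(n/V)$, has absolute row sums $\mathcal O(V)$. Duality gives the first claim.

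For the second, multiply the weight by Selberg's weight $\nu(n)=(\sum_{d\mid n,\,d\le V^{c/10}}\lambda_d)^2$. Here $|\lambda_d|\le1$, $\nu=1$ on the primes in question, and $\nu$ has mean value $\mathcal O(1/\log V)$. Expand the square and apply the display. In the main term, $\phi(q)/q$ is replaced by the mean value of $\nu(n)1_{(n,q)=1}$, which is $\mathcal O(1/\log V)$. The error is $\mathcal O(V^{1-c/4})$. The row sums are now $\mathcal O(V/\log V)$, and $\sum_{p\ge V}p^{-2}\ll1/(V\log V)$.
\end{proof}

\begin{proof}[Proof of \Cref{lem:large}]
\emph{The expansion.} We diagonalize $D$ using the Mellin transform in $x$ and Dirichlet characters in $b=a/Q$, where $(a,Q)=1$. On $x^{i\tau}\bar\chi(a)$, the operator $D$ acts as multiplication by
\[
\varsigma(\chi,\tau)=\E_{p\in\cQ}\,g(p)\bar\chi(p)p^{-i\tau}.
\]
This depends only on the primitive character $\chi^*$ that induces $\chi$. In the $L^2$ sense,
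\begin{equation}\label{eq:SVE}
F_f(x,k,a/Q)=\frac1{2\pi\phi(Q)}\sum_{\chi\bmod Q}\bar\chi(-a)\int_{\mathbb R}Z(\chi,\tau)\,\Omega_k(\tau)\,x^{i\tau}d\tau,
\end{equation}
where
\[
Z(\chi,\tau)=\sum_n\frac{f(n)}{n^{1+i\tau}}\sum_{a'\bmod Q}\chi(a')e(a'n/Q),\qquad
\Omega_k(\tau)=Y\int_1^{1+1/Y}e(-kYv)v^{i\tau}dv .
\]
We have $\sum_k|\Omega_k(\tau)|^2\le1$ by Bessel's inequality, and $\Omega_k(\tau)\ll X^{C+1}/|\tau|$ by integration by parts.

Let $\chi^*$ have conductor $q$. By M\"obius inversion, the sum over $a'$ equals the Gauss sum of $\chi^*$ times
\[
\sum_{d\mid(n,Q/q)}d\,\mu\Big(\frac Q{qd}\Big)\chi^*\Big(\frac Q{qd}\Big)\overline{\chi^*}\Big(\frac nd\Big).
\]
Hence
\begin{equation}\label{eq:Z}
|Z(\chi,\tau)|\le\sqrt q\sum_{d\mid Q/q}|\Lambda_d(\chi^*,\tau)|,\qquad
\Lambda_d(\chi^*,\tau)=\sum_n\frac{f(dn)\overline{\chi^*}(n)}{n^{1+i\tau}}\ll1 .
\end{equation}

\emph{The truncation.} Let $\cE$ be the set of pairs $(\chi^*,\tau)$ with conductor at most $X^C$, $|\tau|\le X^{10C}$, and $|\varsigma(\chi^*,\tau)|\ge\exp(-L^{10/3})$. Let $E$ be the part of \cref{eq:SVE} with $(\chi^*,\tau)\in\cE$, and let $G$ be the rest. Choose a power of two $\ell_1$ with $2C\le\ell_1L^{10/3}/\log X\le4C$. Then $e^{\Theta\ell_1}=X^{o(1)}$.

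There are $\mathcal O(X^{3C})$ labels. So $\|F_f\|_2\ll X^{3C/2}$, and the part of $G$ with $|\tau|>X^{10C}$ has norm $\mathcal O(X^{-1})$. On the remaining part of $G$, the operator $M^{\ell_1}$ has norm at most $X^{-4C}$. This proves (iii).

\emph{Sparseness.} Apply \cref{eq:hybrid} to $\varsigma^r$ with $r=\lceil12C\log X/\log P\rceil$. This Dirichlet polynomial has length at most $(2P)^r$, and its squared coefficients sum to at most $r!/|\cQ|^r$. A well-spaced subset of $\cE$ therefore has size
\[
\ll\big(2r\exp(2L^{10/3})\log^3X\big)^r\log X=X^{o(1)},
\]
by \cref{eq:P}. Thus $\cE$ is covered by $J=X^{o(1)}$ sets of the form $\{\chi^*\}\times[i,i+1)$ with $i\in\Z$. Put $Q_1=\max(J^{12},e^{5\Theta\ell_1})=X^{o(1)}$.

If $d\le Q_1$, then $d$ is prime to all the primes in \cref{eq:f}. So $\Lambda_d$ is $1/\mathcal L$ times a sum of $\mathcal O(\log X)$ products of two Dirichlet polynomials. Both factors are covered by \Cref{lem:HM}, and one is supported on the primes. Take a maximizing point in each unit interval, split these points into two well-spaced sets, and apply the Cauchy--Schwarz inequality. This gives
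\begin{equation}\label{eq:l1}
\sum_{\chi^*:\ q\le Q_1}\int_{(\chi^*,\tau)\in\cE}|\Lambda_d(\chi^*,\tau)|\,d\tau\ll1,\qquad d\le Q_1 .
\end{equation}

\emph{Bounds for $E$.} By \cref{eq:SVE,eq:Z}, we have $|E(x,k,a/Q)|\ll JQ^{-1/3}$. If $Q\le Q_1$, then \cref{eq:l1} removes the factor $J$. In all cases,
\begin{equation}\label{eq:Esup}
|E(x,k,a/Q)|\ll Q^{-1/4}.
\end{equation}
Let $2\le Q_2\le Q_1$. Let $\Lambda^*$ be the supremum of $|\Lambda_d(\chi^*,\tau)|$ over $d,q\le Q_2$ and $|\tau|\le X^{10C}$. Write $Q=qn$, and let $d_2$ be the divisor function. Plancherel's theorem, \cref{eq:Z,eq:l1}, and the bound $q/\phi(qn)\ll\log Q_2/\phi(n)$ give
\begin{equation}\label{eq:El2}
\|E\,1_{Q\le Q_2}\|_2^2\ll\Lambda^*\log Q_2\sum_{n\le Q_2}\frac{d_2(n)^2}{\phi(n)}\ll\Lambda^*(\log Q_2)^5 .
\end{equation}
Since $\Lambda^*\ll1$, taking $Q_2=e^{5\Theta m}$ in \cref{eq:Esup,eq:El2} proves (ii).

Finally, fix $Q_2$. In the factorization of $\Lambda_d$, the second factor is the sum of $g(dn)\overline{\chi^*}(n)n^{-1-i\tau}$ over $X/(100V)<dn\le100X/V$. Split $dn$ into residue classes modulo $dq$ and sum by parts. Strong aperiodicity shows that this factor is $o(1)$, uniformly in $V$ and $|\tau|\le X^{10C}$. The moduli of the prime factors sum over $V$ to at most $\mathcal L$, so $\Lambda^*=o(1)$. Hence $\|E\|_*\le o(1)+\mathcal O(Q_2^{-1/4})$. As $Q_2$ is arbitrary, this proves (i).
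\end{proof}

\end{document}
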